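\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\proclaim}[2]{\medbreak {\bf #1} {\sl #2} \medbreak}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Typical maps with a real critical exponent]
{The regular or Collet-Eckmann dichotomy for every real critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\ell>1$ be any real number. We show that for almost every parameter, the
unimodal map $a-|x|^\ell$ either has an attracting cycle or satisfies the
Collet-Eckmann condition, with a critical orbit which recurs at most
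polynomially fast. The proof uses real variables only. For $\ell=2$ it
recovers the dichotomy of Lyubich and Avila-Moreira without complex bounds,
rigidity or hyperbolicity of renormalization.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

{\it The aim of this paper is to free the regular or stochastic dichotomy from
complex analysis, and so from the assumption that the critical exponent is an
even integer. Apart from classical facts about interval maps, the proofs of
Theorems A and B quote a single result, a theorem of Gao and Shen, at the last
step.}

\medskip

Fix a real number $\ell>1$ and let
$$
f_a(x)=a-|x|^\ell, \qquad
-(\ell-1)\ell^{-\ell/(\ell-1)} \leq a \leq 2^{1/(\ell-1)}.
$$
These are the parameters for which $f_a$ has an invariant interval. The map is
{\it regular} if it has a hyperbolic attracting cycle.

For $\ell=2$, Lyubich \cite{L} proved that almost every non-regular map has an
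absolutely continuous invariant measure. Avila and Moreira \cite{AM} showed
that almost every such map is Collet-Eckmann, with polynomial recurrence of the
critical orbit. Their conclusion survives quasisymmetric changes of parameter
\cite{AMqs}, so the holonomy maps of \cite{ALM} carry it to analytic families
with a quadratic critical point \cite{AM1}, as predicted by the conjecture of
Palis \cite{Pa}. For even integers $\ell \geq 4$, almost every map is regular,
Collet-Eckmann or infinitely renormalizable \cite{ALS}; see \cite{AL} and
\cite{C} for renormalization and for analytic families of those degrees.

All these works compare phase space with parameter space by means of
holomorphic motions. When $\ell$ is not an even integer the map has no
holomorphic extension to a neighborhood of its critical point, and much less is
known. Renormalization has periodic points \cite{M2}, and its horseshoes of
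bounded type are hyperbolic when $\ell$ is close to an even integer \cite{GY}.
Transversality at superattracting parameters holds when $\ell$ is large in
terms of the combinatorics \cite{LSvS}. A recent preprint \cite{BR}, which we
do not use, addresses monotonicity of entropy. To our knowledge, the typical
dynamics had not been determined for any exponent other than an even integer,
and the infinitely renormalizable parameters were not known to be a null set.

We treat all exponents at once.

\proclaim{Theorem A.}
{Let $\ell>1$. For Lebesgue almost every $a$, either $f_a$ is regular or it is
Collet-Eckmann:
$$
\liminf_{n \to \infty} \frac {\ln |Df_a^n(f_a(0))|} {n}>0.
$$}

\proclaim{Theorem B.}
{Let $\ell>1$. For Lebesgue almost every $a$ such that $f_a$ is not regular,
$$
\limsup_{n \to \infty} \frac {-\ln |f_a^n(0)|} {\ln n} \leq 1.
$$}

Collet-Eckmann maps have an absolutely continuous invariant probability measure
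(see for instance \cite{BRSS}). So for every $\ell$ almost every map is regular
or stochastic, and infinitely renormalizable maps have measure zero.

The proof rests on a convexity property of first landing maps. It makes the
velocities of nice points solve an integral equation with a positive kernel,
and this equation takes the place of the holomorphic motion. We use the exact
form of the family, and make no claim about general smooth or multimodal
families.

Several ingredients have a history. The description of closest returns in
\S\ref{comb} goes back to Guckenheimer \cite{G}, and nice intervals to Martens
\cite{M1}. Convexity and invariant cones were used for period doubling by
Eckmann and Epstein \cite{EE}. The transversality condition is Tsujii's
\cite{T}. The outline of \S\ref{stat}, where a small scaling factor appears
with definite probability and then reinforces itself, follows \cite{AM} and
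\cite{ALS}. Lemma \ref{summable} is a variant of an estimate of Martens and
Nowicki \cite{MN}.

\section{General definitions}

\subsection{The family}

We put $N=\ell-1$, $f=f_a$, and write $v=a$ for the critical value. The
invariant interval is $[-B,B]$, where $B$ is the largest root of $B^\ell-B=a$.
For negative $a$ other than the left endpoint there is an attracting fixed
point, so we assume $0 \leq a \leq 2^{1/N}$.

The letters $C$ and $c$ denote positive constants which depend only on $\ell$
and may change from line to line. We write $X \lesssim Y$ for $X \leq CY$, and
$X \asymp Y$ if also $Y \lesssim X$.

\subsection{Negative Schwarzian derivative}

We use the following classical facts, see \cite{MvS}.

\begin{description}
\item[S1] If $f^n$ is a diffeomorphism on an interval, $|Df^n|$ attains its
minimum at an endpoint. The inverse $\psi$ does not expand hyperbolic metrics
of intervals, and $|\psi'|^{-1/2}$ is concave.
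\item[S2] A non-repelling cycle attracts $0$. The component of its basin which
contains $0$ is periodic, and its closure meets the cycle.
\item[S3] If all cycles avoiding an open neighborhood of $0$ are repelling,
then $f$ is uniformly expanding along orbits which avoid it.
\end{description}

We call $f$ {\it Misiurewicz} if all cycles are repelling and $0$ is not
recurrent. By S3 such a map is Collet-Eckmann.

\subsection{Inverse branches}

Let $\psi$ be an inverse branch of $f^{n-1}$, $n \geq 1$, and write its orbits
as $x_1=\psi(x),x_2,\dots,x_n=x$. We call $n$ its {\it length}. Since $f$ is
even, we allow ourselves to replace $\psi(x)$ by $\psi(-x)$. Define
$$
\rho_j=\frac {x} {x_j} \frac {dx_j} {dx} \quad (\rho_n=1), \qquad
Z=1+\frac {x\psi''} {\psi'}, \qquad A=\ell-Z=N\sum_{j=1}^n \rho_j.
$$
The inequality $A \geq 0$ says that $|\psi^{-1}|^\ell$ is convex. If the orbit
is cut into $x_1,\dots,x_j$ and $x_{j+1},\dots,x_n$, then
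\begin{equation} \label{cut}
A=A(\text{second piece})+\rho_j \, A(\text{first piece}).
\end{equation}

For $0 \leq x \leq t$ and $z \geq 1$ let
$$
w(x,t)=\frac {t-x} {t+x}, \qquad T_w(z)=\frac {z+w} {1+zw}.
$$
Thus $1 \leq T_w(z) \leq z$. Since $T_w'(z)=(1-w^2)/(1+zw)^2$,
\begin{equation} \label{slope}
T_{w(x,t)}(z-m) \leq T_{w(x,t)}(z)-(x/t)^C m
\qquad (1 \leq z-m \leq z \leq 2\ell).
\end{equation}

\begin{lemma} \label{inward}
Let $\psi$ be defined on $[0,t]$, with $Z(t) \leq z$ and $z \geq 1$. Then
$Z(x) \leq T_{w(x,t)}(z)$ on $[0,t]$. If $\psi$ is defined on $[-t,t]$, then
$Z(-t) \geq 1/z$. If $Z(\pm t) \leq 2\ell$, then $\psi$ has bounded distortion
on $[-t,t]$.
\end{lemma}

\begin{pf}
We may assume $z>1$. Let $\eta=|\psi'|^{-1/2}$, so that $Z=1-2x\eta'/\eta$, and
let $P=t(z+1)/(z-1)$. The function $\eta+(P-x)\eta'$ is non-negative at $t$,
and non-increasing by S1. So $\eta'/\eta \geq -1/(P-x)$ to the left of $t$.
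All assertions follow.
\end{pf}

\begin{lemma} \label{mobius}
Let $\phi=(a-\psi)^{1/\ell}$ be defined and positive on $[x,p]$, with
$\phi(p)=p$ and $\phi'(p)=\rho$. Put $\zeta(x)=(x+p)/(x-p)$. Then
$$
\rho \, \big(\zeta(\phi(x))-\ell\big) \geq \zeta(x)-Z(p).
$$
\end{lemma}

\begin{pf}
Let $M$ be the M\"obius map with the same $2$-jet as $\phi$ at $p$. Since
$1+p\phi''(p)/\phi'(p)=Z(p)-N\rho$, the inequality is an identity for $M$. The
concave function $|\phi'|^{-1/2}$ lies below its tangent $|M'|^{-1/2}$, so
$|\phi(x)-p| \geq |M(x)-p|$. As $\zeta(\phi)=1+2p/(\phi-p)$ and
$\rho(\phi(x)-p)<0$, the result follows.
\end{pf}

\section{The combinatorics of nice points} \label{comb}

\subsection{Levels and landing branches}

A point $t \in (0,B]$ is {\it nice} if its orbit never enters $(-t,t)$. A
{\it level} is a nice point $y$ whose orbit falls on a repelling cycle. By S2,
every non-repelling cycle meets $(-y,y)$. So the set $\Lambda$ of points which
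never enter $(-y,y)$ is hyperbolic, and has box dimension less than $1$. If
$v \in \Lambda$ then $f$ is Misiurewicz.

Until the end of \S\ref{motion} we fix a level $y$, and nice points are always
taken in $[y,B]$. Constants do not depend on $a$ or $y$.

A {\it landing branch} to a nice point $t$ is an inverse branch defined on
$[-t,t]$ such that $|x_j|>t$ whenever $j<n$ and $|x|<t$. Its {\it landing
domain} is $\psi(-t,t)$. Every orbit stopped at its first entry into $(-t,t)$
belongs to a landing branch, because $x_j$ cannot reach $\pm t$ while $|x|<t$.

\subsection{Gaps}

A {\it gap} is a component of the set of points of $[y,B]$ which are not nice.

\begin{lemma}
Let $G=(p,q)$ be a gap. There are $n \geq 1$ and a sign such that $g=\pm f^n$
is a decreasing diffeomorphism from $[p,q]$ onto $[-q,p]$, with $|g'|>1$. For
$t \in G$ we have $|g(t)|<t$, and $|f^j(t)|>q$ for $0<j<n$.
\end{lemma}

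\begin{pf}
Take a point of $G$ and let $n$ be the first time at which it comes closer to
$0$. Consider the maximal interval around it where $|f^n(t)|<t<|f^j(t)|$ for
$0<j<n$. At an endpoint one of these inequalities is an equality. So the
endpoint is nice and satisfies $|f^n(t)|=t$, and the interval is $G$. The
cycles of $p$ and $q$ are repelling, so $|Df^n|>1$ on $[p,q]$ by S1. This
forces $f^n(p)$ and $f^n(q)$ to have opposite signs. Finally, for $0<j<n$ the
point $|f^j(t)|$ comes closer to $0$ in less than $n$ steps, so it is not in
$(p,q]$.
\end{pf}

We attach the following objects to $G$. The landing branch to $q$ with
$\psi_G \circ g=f$ is denoted by $\psi_G$, and $Z_G$, $A_G$ refer to it. We put
$$
r=1/|g'(p)|<1, \qquad \eps=w(p,q).
$$
The map $\chi_G=\psi_G \circ g^{-1}$ is a landing branch to $p$. Its landing
domain $D_G$ has $f(p)$ as left endpoint. If $v \in \overline {D_G}$ we put
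$\omega(G)=0$. Otherwise we define $\omega=\omega(G)>0$ by
$D_G=(f(p),f(\omega))$; then $\omega$ never returns to $(-p,p)$.

On $(\omega,p)$ the first return to $(-p,p)$ is, up to sign, the increasing map
$g^2$, and $g^2(\omega)=-p$ if $\omega>0$. If $p>y$, then $p$ is the outer
endpoint of a gap $(p',p)$, whose branch is $\chi_G$, and $g^2(p')=-p'$. Note
also:
\begin{equation} \label{trap}
\begin{gathered}
\text{a nice point in $(\omega,p]$ returns to $[-p,p]$ forever,}\\
\text{and visits $\pm \overline G$ along each iterate of $g^2$.}
\end{gathered}
\end{equation}

\subsection{Descents}

A {\it descent} is an orbit $x_1,\dots,x_n$ with $|x_j|>|x_n|$ and
$|x_j| \geq y$ for $j<n$. If $n>1$, the least of $|x_1|,\dots,|x_{n-1}|$ lies
in a gap $G=(p,q)$, and we say that the descent, or its branch, goes
{\it through} $G$. The descent then consists of an orbit of a landing branch
$\psi^0$ to $q$, followed by one or more orbits of $\psi_G$. So its branch is
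defined on $[-q,p]$, and restricts to a landing branch to $p$.

A {\it marked} descent comes with a threshold $\tau \in [y,B]$ such that
$|x_n|<\tau \leq |x_j|$ for $j<n$. It is {\it trapped} by $G$ if $x_1 \in D_G$,
and $x_{j+1} \in D_G$ whenever $j<n$ and $|x_j|<p$. It is {\it admissible} if
for every gap $G$ containing some $|x_j|$, $j<n$,
\begin{itemize}
\item either $|x_n|<\omega(G)$ or the descent is trapped by $G$, and
\item $g^2$ vanishes somewhere in $[\omega(G),p]$.
\end{itemize}
The second condition is automatic if $p>y$. We need two examples.

\subsubsection{Closest returns}
If $t$ lies in a gap, the orbit from $f(t)$ to $\pm g(t)$, marked by $\tau=t$,
is admissible. Indeed it is trapped by every outer gap $G$ with $\omega(G)<t$.

\subsubsection{Landings to good levels} \label{goodlevels}
The level $y$ is {\it good} if no gap has $0<\omega(G)<y$, and if the second
condition above holds for the gap with $p=y$, when there is one. An orbit of a
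landing branch to a good level, marked by $\tau=y$, is admissible provided its
landing domain meets $f(-p,p)$ for every gap with $\omega=0$. This covers all
landing domains which meet $f(-y,y)$.

\subsection{Strategy}

We would like to have $A \geq c$ for all descents. We prove this with possible
exceptions just inside the inner endpoint of a gap, and we show that along an
admissible descent each exception is paid for by the returns that follow it.
This is enough to conclude that, as $a$ grows, nice points move away from $0$
and cannot accelerate much. It gives one-sided distortion control in parameter
space. One side suffices, because we only compare a set of parameters with what
lies to its right.

\section{Convexity of landing branches}

\subsection{The basic estimate}

For a gap $G$ let $z=z(G)$ be the unique root in $(\ell,2\ell)$ of
$z^2(z-\ell)=\ell r^2(\ell z-1)$. Let
$$
w_*=\frac {z-\ell} {\ell z-1}=\frac {\ell r^2} {z^2}.
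$$
Then $z-\ell \asymp r^2$, so $r^2/\ell-w_* \asymp r^4$. We also have
\begin{equation} \label{debt}
T_w(z)-\ell=\frac {(\ell z-1)(w_*-w)} {1+zw}, \qquad
\ell z-1=\frac {\ell^2-1} {1-\ell w_*} \leq \frac {\ell^2-1} {1-r^2}.
\end{equation}
Define the {\it margin} of $G$ by $m(G)=\ell-\max\{1,Z_G(q),Z_G(-q)\}$.

With $\zeta$ as in Lemma \ref{mobius}, let $d=1/(\ell-\zeta)$. This function is
decreasing on $[-p,p]$. For $0 \leq x \leq p$ and $w=w(x,p)$,
\begin{equation} \label{d}
d(x)=\frac {w} {1+\ell w}, \qquad d(-x)=\frac {1} {\ell+w}, \qquad
\ell-T_w(\ell)=(\ell^2-1)\,d(x).
\end{equation}

\begin{lemma} \label{onegap}
Suppose that $m=m(G) \geq 0$. Then:
\begin{enumerate}
\item $T_\eps(\ell)+r\ell \leq z+r/z$.
\item The branch $\chi_G$ satisfies
$A(\pm p) \geq (1-r)(\ell-T_\eps(\ell-m)) \geq 0$.
\item $d(x) \geq r^2 d(g^2(x))$ on $[\omega,p]$. If $p>y$, then
$w(p',p) \geq r^2/\ell$.
\item A branch through $G$ satisfies
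$Z(-q) \leq \max\{\ell,Z^0(q),Z^0(-q)\}-m$, where $Z^0$ refers to its initial
piece $\psi^0$.
\end{enumerate}
\end{lemma}

\begin{pf}
By Lemma \ref{inward}, $A_G \geq m$ on $[-q,q]$ and
$Z_G(\pm p) \leq T_\eps(\ell-m)$.

(1) Lemma \ref{mobius} for $\phi=g^{-1}$ and $x=-q$ gives
$\eps+r/\eps \leq T_\eps(\ell)+r\ell$. If $\tilde z=r/\eps$, this inequality is
equivalent to $\tilde z^2(\tilde z-\ell) \leq \ell r^2(\ell \tilde z-1)$. Hence
$\tilde z \leq z$, that is, $\eps \geq r/z$. The same computation gives
$T_{r/z}(\ell)+r\ell=z+r/z$, and $T_w(\ell)$ decreases with $w$.

(2) By \eqref{cut}, $A(p)=(1-r)A_G(p)$. At $-p$ the factor $\rho_j$ is
positive, so $A(-p) \geq A_G(-p)$.

(3) Apply Lemma \ref{mobius} to the inverse of $g^2$, where $\rho=r^2$ and
$Z(p) \leq \ell$. At $x=p'$ we get
$w \geq r^2(1+\ell w)/(\ell+w) \geq r^2/\ell$.

(4) Cut the orbit ending at $-q$ at its visits to $\pm q$. All factors $\rho_j$
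in \eqref{cut} are then in $(0,1)$, and the pieces given by $\psi_G$ have
$A \geq m$.
\end{pf}

\begin{prop} \label{convex}
For every gap $G=(p,q)$:
\begin{enumerate}
\item[(a)] $m(G) \geq 0$;
\item[(b)] every branch through $G$ satisfies
$Z(\pm p) \leq z-(p/q)^C m(G)$.
\end{enumerate}
In particular a landing branch to $t$ has $Z(\pm t) \leq \ell$, unless it goes
through a gap whose inner endpoint is $t$.
\end{prop}

\begin{pf}
The last assertion follows from (a) and (b) for the gap concerned. Indeed, a
nice point $t<p$ satisfies $t \leq p'$, so $w(t,p)>w_*$, and we apply Lemma
\ref{inward} and \eqref{debt}.

We use induction on the length, proving first (b) for branches of length $n$
and then (a) for gaps such that $\psi_G$ has length $n$. For $n=1$ we have
$Z=1$.

(b) Cut the orbit at its last visit to $\pm G$. The first piece is a shorter
branch, which either goes through $G$ or is a landing branch to $q$. In both
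cases it is defined on $[-p,p]$, and $Z(\pm p) \leq z$ by induction. By Lemma
\ref{inward} it also has $Z(\pm p) \geq 1/z$. So for the whole branch,
\eqref{cut} gives
$$
Z(p) \leq T_\eps(\ell-m(G))+r(\ell-1/z) \leq z-(p/q)^C m(G),
$$
by \eqref{slope} and Lemma \ref{onegap}(1).

For the other endpoint, let $z^+=z(G^+)$ if $\psi^0$ goes through a gap $G^+$
with inner endpoint $q$, and $z^+=\ell$ otherwise. By induction
$Z^0(\pm q) \leq z^+$, so $Z(-q) \leq z^+-m(G)$. Also $T_\eps(z^+) \leq \ell$,
by Lemma \ref{onegap}(3) for $G^+$ in the first case. Hence
$Z(-p) \leq \ell-(p/q)^C m(G)$.

(a) The branch $\psi_G$ goes through a gap $G^+=(p^+,q^+)$ with $p^+ \geq q$.
If $p^+>q$, use (b) as at the start of the proof. If $p^+=q$, then
$\psi_G=\chi_{G^+}$ and we use Lemma \ref{onegap}(2).
\end{pf}

\begin{cor} \label{bounds}
Landing branches have bounded distortion. For every gap, $q \lesssim p$ and
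$\eps \asymp r$, and
$$
-1 \leq \rho(t):=\frac {g(t)} {tg'(t)} \leq 1-c \qquad (p \leq t \leq q).
$$
If $g^2$ vanishes in $[\omega,p]$, then $r \leq 1-c$.
\end{cor}

\begin{pf}
The distortion is bounded by Lemma \ref{inward}, since $z<2\ell$. Therefore
$q^\ell-p^\ell=\psi_G(p)-\psi_G(-q) \asymp q\psi_G'(p)=\ell q p^N r$, which
gives $q \lesssim p$ and $\eps \asymp r$.

Clearly $|\rho| \leq 1$. The function $|g|^\ell$ is convex in the variable
$t^\ell$ and vanishes in $(p^\ell,q^\ell)$, so $\rho \leq 1-(p/q)^\ell$.

In the same way, let $H$ be $|g^2|^\ell$ as a function of $t^\ell$, and let
$s_0 \geq 0$ be its zero. Then $H$ is convex, $H(p^\ell)=p^\ell$ and
$H'(p^\ell)=r^{-2}$. Since $\chi_G$ has bounded distortion, $H' \leq r^{-2}/2$
on a definite part of $[s_0,p^\ell]$. Integration gives
$1 \leq (1-c)r^{-2}$.
\end{pf}

\subsection{Sums along orbits}

\begin{lemma} \label{sums}
There is $c_0>0$ such that every landing branch to $t$ extends to
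$|x| \leq (1+c_0)t$ with bounded distortion, and satisfies
$\sum_{j<n}|\rho_j| \lesssim |x|/t$ there. Every descent satisfies
$\sum_j |\rho_j| \lesssim 1$.
\end{lemma}

\begin{pf}
Let $K_j$, $j<n$, be the interval described by $x_j$ when $|x|<t$, and let
$E=\bigcup K_j$. The intervals $\pm K_j$ are disjoint. We claim that
$E \cup -E$ has density $\lesssim (t/p)^c$ in every gap $G=(p,q)$ with
$p \geq t$.

If $|x|>t$ lies in a gap with inner endpoint $p(x)$, let $R(x)$ be the first
entry of $x$ into $(-p(x),p(x))$. Choose $x \in G$ uniformly at random, and let
$\kappa$ be the number of iterates of $R$ which bring it into $(-t,t)$. The
event $\kappa \geq i$ splits into landing domains. On each of them
$p(R^{i-1}x)$ is constant, and $R^i$ maps onto the symmetric interval of this
radius with bounded distortion. This has two consequences.

First, since $q \lesssim p$ for all gaps, the expectation of $|R^ix|^{-1/2}$ on
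$\kappa \geq i$ is at most $C^i p^{-1/2}$. So $\kappa \leq k$ has probability
at most $C^k(t/p)^{1/2}$.

Second, the law $\mu_i$ of $R^ix$ on $\kappa>i$ has comparable densities at $x$
and $-x$. Let $\mu_i^E$ be the part of $\mu_i$ coming from points with
$Rx,\dots,R^ix \in E$, and let a bar denote the image under $x \mapsto |x|$. If
$\bar\mu_{i-1}^E \leq (1-c)^{i-1}\bar\mu_{i-1}$, then
$\mu_i^E \leq (1-c)^{i-1}1_E\,\mu_i$, because $R$ is even. As $E$ and $-E$ are
disjoint, $\bar\mu_i^E \leq (1-c)^i\bar\mu_i$. So the probability that
$\pm x \in E$ and $\kappa>k$ is at most $(1-c)^k$.

Taking for $k$ a small multiple of $\ln(p/t)$ proves the claim. Summing over
the gaps, $\sum |K_j|/\dist(K_j,0) \lesssim 1$. By bounded distortion,
$F=\sum_{j<n}|dx_j/dx|/|x_j| \lesssim 1/t$ on $[-t,t]$. Since
$|F'| \leq \ell F^2$ and $|\psi''/\psi'| \leq NF$, these bounds persist a
definite distance beyond $\pm t$.

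Consider now a descent through $(p,q)$. Cut it at its visits to $(-q,q)$. Each
piece belongs to a landing branch to $q$. At each visit the factor $\rho(t)$
has modulus at most $1$, and except for the last it lies in $[0,1-c]$. So the
sum is bounded by a geometric series.
\end{pf}

\subsection{Uniform margins}

\begin{lemma} \label{margin}
Every gap satisfies $m(G) \geq c$.
\end{lemma}

\begin{pf}
Put $G_0=G$, and let $G_{i+1}=(p_{i+1},q_{i+1})$ be the gap through which
$\psi_{G_i}$ goes. The chain ends at the gap whose branch has length $1$, where
$m=N$. Let $w_i=w(q_i,p_{i+1})$. We have
\begin{equation} \label{inherit}
m(G_i) \geq (q_i/q_{i+1})^C m(G_{i+1})+c\,\eps_{i+1}^4+
c\max\{0,w_i-C\eps_{i+1}^2\}.
\end{equation}
If $w_i>0$ this follows from Proposition \ref{convex}(b), \eqref{slope} and
\eqref{debt}, since $w_i \geq r_{i+1}^2/\ell$. If $w_i=0$ it follows from Lemma
\ref{onegap}(2), since $r_{i+1} \leq 1-c$ and $r_{i+1} \asymp \eps_{i+1}$.

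Suppose that $m(G_0) \to 0$ along a sequence of maps and gaps, and put $t=q_0$.
Iterating \eqref{inherit} while $q_i \leq 2t$, we see that the $G_i$ which meet
$(t,2t)$ have length $o(t)$, and that they cover $(t,2t)$ up to measure $o(t)$.
We show that this is too much.

Let $I=(-t,t)$ and $I^+=(1+b)I$, with $b \leq c_0$. Let $K_j \subset K_j^+$,
$j<n$, be their pullbacks along the orbit of $\psi_G$. We fix $b$ so small that
$|K_j^+| \leq \frac65|K_j|$, and that $K_j$ meets $2I$ whenever $K_j^+$ meets
$I^+$. For $i \geq 1$, one of $\pm G_i$ contains an interval $K_{j_i}$, and is
the pullback of $(-q_i,p_i)$ by the same branch. Every other $K_j$ is carried
by successive closest returns, which are expanding, onto some $K_{j_i}$ closer
to $0$. So all $K_j^+$ which meet $I^+$ have length $o(t)$. Since the $\pm K_j$
are disjoint and lie outside $I$, their total length is at most
$\frac65(b+o(1))t$.

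Thus $V=I^+ \setminus \bigcup_{j<n}K_j^+$ contains all but $o(t)$ of $I$, and
$|V \setminus I| \geq bt/2$. Its pullbacks $V_j \subset K_j^+$ satisfy
$|V_j| \geq (1+c_1)|K_j|$, with $c_1>0$ depending only on $\ell$. The sets
$\pm V_j$ are disjoint, because $V$ is disjoint from all its pullbacks.

Fix a small $b'>0$. If $G_i \subset (t,(1+b')t)$, then
$|G_i| \leq (1+Cb')|K_{j_i}|$. Summing $|V_{j_i}|$ over those $i$, we get
$$
\frac {1+c_1} {1+Cb'}\,(b'-o(1))\,t \leq (b'+o(1))\,t.
$$
This is impossible when $Cb'<c_1$.
\end{pf}

\subsection{Compensation}

Consider a marked descent and $t \in [\tau,B]$. An index $j$ is a {\it visit}
if $j=n$ or $|x_j|<t$. Cutting after each visit splits the orbit into descents,
which we call {\it blocks}. Let $\#_t$ be the number of blocks, and let $S_t$
be the sum of their values of $A$.

\begin{prop} \label{positive}
For every admissible descent, $S_t \asymp \#_t$ for all $t \in [\tau,B]$.
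\end{prop}

\begin{pf}
The upper bound follows from Lemma \ref{sums}. For the lower bound, note first
that a block of length $1$ has $A=N$. Consider a longer block, going through a
gap and ending at $x$. If $|x|$ is less than the inner endpoint of that gap,
let $G$ be that gap and $\psi^*$ the branch of the block. If $|x|$ lies in the
gap, then $A \geq c$ by Lemmas \ref{onegap}(4) and \ref{margin}, unless the
initial piece $\psi^0$ goes through an adjacent outer gap. In that case let $G$
be the outer gap and $\psi^*=\psi^0$.

In both remaining cases $\psi^*$ is a landing branch to $p$ through $G=(p,q)$,
and $|x|<p$, $t<q$. Let $w=w(|x|,p)$. By Proposition \ref{convex}(b) or Lemma
\ref{onegap}(4), together with Lemma \ref{margin}, we have
$Z(x) \leq T_w(z-c)$. Hence
\begin{equation} \label{block}
A \geq c-\max\{0,T_w(z)-\ell\}.
\end{equation}
If the descent is trapped by $G$, it is a concatenation of orbits of $\chi_G$.
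Such an orbit has only one point in $(-q,q)$ before its end, namely its point
in $\pm G$, and for $\psi^*$ this point is not a visit. So $\psi^*=\chi_G$.
This branch has $Z(\pm p) \leq \ell-c$ by Lemma \ref{onegap}(2), and again the
block has $A \geq c$.

We are left with {\it exceptional} blocks, for which $w<w_*$ and
$|x_n|<\omega$. Put $e_0=|x|$; note that $e_0>p'>\omega$. Define
$e_{i+1}=|g^2(e_i)|$, and stop at the first $k$ such that $e_k \leq \omega$ or
$g^2(e_k)<-e_0$. Since $g^2(e)<e$ on $(\omega,p)$, we have $e_i \leq e_0$ for
$i \leq k$. Since $|x_n|<\omega$, the descent does not end before $e_k$ is
reached. So $e_1,\dots,e_k$ are moduli of visits, and $k \geq 1$.

By Lemma \ref{onegap}(3), $d(e_i) \geq r^2d(e_{i+1})$ for $i<k$, and
$d(e_k) \geq r^2d(-e_0)$. Adding these inequalities and using \eqref{d},
$$
(1-r^2)\sum_{i=1}^k d(e_i) \geq \frac {r^2} {\ell+w}-\frac {w} {1+\ell w}
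\geq \frac {r^2/\ell-w} {1+\ell w} \geq \frac {w_*-w} {1+zw}.
$$
By \eqref{debt}, this gives
\begin{equation} \label{paid}
(\ell^2-1)\sum_{i=1}^k d(e_i) \geq T_w(z)-\ell.
\end{equation}
Every block after $e_0$ and up to $e_k$ is an orbit of $\chi_G$ or of $\psi_G$,
so it has $A \geq c$. The one which ends at $\pm e_i$ also has
$A \geq (\ell^2-1)d(e_i)$, by \eqref{d}. Group these blocks with the
exceptional one. By \eqref{block} and \eqref{paid} the sum of $A$ over the
group is at least $c$. It is also at least $c\#-C$, where $\#$ is the size of
the group. So it is $\gtrsim \#$. Forming such groups from left to right proves
the proposition.
\end{pf}

\section{The motion of nice points} \label{motion}

\subsection{Velocities}

When $a$ varies a little, each point of $\Lambda$ has a continuation with the
same itinerary. The point $y$ remains a level, and gaps and landing domains
persist. We continue a point $t$ of a gap by keeping $g(t)/t$ constant. This is
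possible because $g(t)/t$ has negative derivative, and at the endpoints it
agrees with the motion of $\Lambda$. We continue a marked descent by keeping
$x_n/\tau$ constant. Taking $\tau=y$, this defines a motion of the landing
domains to $y$.

A dot denotes the derivative in $a$ along these motions. Put
$$
U(t)=(\ln t)^{\textstyle\cdot}, \qquad W(t)=\dot U(t), \qquad t \in [y,B].
$$
Let $\alpha(X)=\dot X$ for $X$ in $\Lambda$ or in a landing domain to $y$. We
have $U(B)=1/(\ell B^\ell-B) \asymp 1$ and $|W(B)| \lesssim 1$.

\begin{lemma}
The functions $U$, $W$ and $\alpha$ are absolutely continuous.
\end{lemma}

\begin{pf}
In this proof constants may depend on $a$ and $y$. Two points of $\Lambda$ at
distance $h$ separate at a time $k=O(|\ln h|)$, when $|Df^k|$ is of order
$1/h$. Differentiating the inverse branch of $f^k$ in $a$, we see that their
first two derivatives differ by $O(h\ln^2h)$. On a gap or landing domain whose
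branch has length $n$ our functions have derivative $O(n^2)$. These intervals
have total length exponentially small in $n$. So the functions are H\"older of
every exponent less than $1$, and they are $C^1$ with integrable derivative off
a closed set of box dimension less than $1$. This implies absolute continuity.
\end{pf}

Define signed measures $\nu$ and $\nu'$ on $[y,B]$ by $\nu[t,B]=U(t)$ and
$\nu'[t,B]=W(t)$. Each consists of an atom at $B$ and a density with respect to
$dt/t$. These densities are $k=-tU'$ and $-tW'$.

For a marked descent let $u_j=(\ln|x_j|)^{\textstyle\cdot}$ and $U_j=U(|x_j|)$
for $j<n$, and let $u_n=U_n=U(\tau)$. Put
$$
\Sigma=N\sum_{j=1}^n u_j.
$$
Let $\rho_j^t$ be the factor $\rho_j$ of the index $j$ within its own block,
for the blocks defined by $t$. Then
\begin{equation} \label{u}
u_j=\int_{[\tau,B]} \rho_j^t\,d\nu(t), \qquad
\Sigma=\int_{[\tau,B]} S_t\,d\nu(t).
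\end{equation}
The first formula is clear for $j=n$. For $j<n$, let $x_i$ be the next point
closer to $0$ than $x_j$, and $\rho=\rho(|x_j|)$. By the definition of the
motion in gaps, $u_j-U_j=\rho(u_i-U_j)$. We have $\rho_j^t=\rho_i^t=1$ for
$t>|x_j|$, and $\rho_j^t=\rho\,\rho_i^t$ otherwise. So the formula passes from
$i$ to $j$. The second formula is the sum of the first.

For $t$ in a gap let $\Sigma(t)$ refer to its closest return. Use $g(t)/t$ as a
coordinate on the gap. The derivative of $\ln t$ in this coordinate is
$1/(g'-g/t)$, and its logarithmic derivative in $a$ is $tU'=-k$. Since
$(\ln|g'|)^{\textstyle\cdot}=\Sigma$, we get the first of the equations
\begin{equation} \label{volterra}
k=\frac {\Sigma} {1-\rho}, \qquad
-tW'=\dot k-k^2=\frac {\dot\Sigma} {1-\rho}-(1+\rho)k^2
\leq \frac {\dot\Sigma} {1-\rho}.
\end{equation}
The second follows by differentiating once more, using $\dot\rho=-\rho\Sigma$.

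For a signed measure $\sigma$ define
$$
\KK\sigma(t)=\frac {1} {1-\rho(t)}\int_{[t,B]}S_{t'}\,d\sigma(t'),
$$
where $S_{t'}$ refers to the closest return of $t$. Thus $k=\KK\nu$.

\begin{lemma} \label{comparison}
Let $\sigma$ be the sum of a non-negative atom at $B$ and of
$\varphi\,dt/t$, with $\varphi$ integrable. If $\varphi \geq \KK\sigma$ almost
everywhere, then $\sigma \geq 0$.
\end{lemma}

\begin{pf}
By Proposition \ref{positive} the kernel lies between $0$ and $Cn(t)$, where
$n(t)$ is the time of the closest return. So the mass $M(t)$ of the negative
part of $\sigma$ in $[t,B]$ satisfies $-tM' \leq Cn(t)M$ and $M(B)=0$. As
$n(t)$ is integrable, $M=0$.
\end{pf}

\begin{cor} \label{sigma}
The measure $\nu$ is positive. Every admissible descent satisfies
$$
\Sigma \asymp \sum_{j=1}^n U_j \asymp \sum_{j=1}^n |u_j|.
$$
In particular $\Sigma \gtrsim U(\tau)$ and $\Sigma \gtrsim n$.
\end{cor}

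\begin{pf}
Apply Lemma \ref{comparison} to $\nu$. Then use \eqref{u} and
$\int \#_t\,d\nu=\sum U_j$. We have $S_t \asymp \#_t$, and
$\sum_j|\rho_j^t| \lesssim \#_t$ by Lemma \ref{sums}.
\end{pf}

\subsection{Accelerations}

Since $\rho_j=x_n/(x_jDf^{n-j}(x_j))$, any motion of an orbit satisfies
\begin{equation} \label{Adot}
|\dot A| \lesssim \sum_{j<n}|\rho_j| \cdot \sum_{j \leq n}|u_j|.
\end{equation}

\begin{prop} \label{accel}
Every admissible descent satisfies $\dot\Sigma \leq CU(\tau)\Sigma$.
\end{prop}

\begin{pf}
Write $\Sigma=\sum \gamma_jU_j$, where $\gamma_n=S_\tau$ and $\gamma_j$ is the
jump of $S_t$ at $t=|x_j|$. By \eqref{cut} and Lemma \ref{sums},
$|\gamma_j| \lesssim 1$. For $j<n$ the point $|x_j|$ lies in a gap, so the
derivative of $U_j$ is $W(|x_j|)-k(|x_j|)(u_j-U_j)$. Therefore
$$
\dot\Sigma=\int S_t\,d\nu'+\int \dot S_t\,d\nu
-\sum_{j<n}\gamma_j\,k(|x_j|)(u_j-U_j),
$$
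where $\dot S_t$ is the sum of $\dot A$ over the blocks, and all integrals are
over $[\tau,B]$.

By \eqref{Adot}, $|\dot S_t| \lesssim \sum|u_j| \lesssim \Sigma$. So the second
term is $O(U(\tau)\Sigma)$. In the third,
$|u_j-U_j| \leq \int_{t \leq |x_j|}|\rho_j^t|\,d\nu$. For $t \leq |x_j|$ the
closest return of $x_j$ takes place inside the block of $j$. So by
\eqref{volterra} and Corollary \ref{sigma}, $k(|x_j|)$ is at most a constant
times the sum of the $U_i$ over this block. Summing first inside each block, we
see that the third term is also $O(U(\tau)\Sigma)$. Thus
\begin{equation} \label{second}
\dot\Sigma \leq \int S_t\,d\nu'+C_0U(\tau)\Sigma.
\end{equation}

Let $\hat U=U$ on $[y,B)$ and $\hat U(B)=U(B)/2$, so that
$\int \hat U\,d\nu=U(\tau)^2/2$. Both $\#_t$ and $U(\tau)-\hat U(t)$ are
non-negative and non-decreasing in $t$. Chebyshev's integral inequality gives
\begin{equation} \label{cheb}
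\int S_t\,(U(\tau)-\hat U)\,d\nu \gtrsim
\frac {U(\tau)} {2}\int \#_t\,d\nu \gtrsim U(\tau)\Sigma.
\end{equation}
Let $\sigma=C_1\hat U\nu-\nu'$, with $C_1$ large. Its atom is positive. By
\eqref{volterra} and \eqref{second}, its density at $\tau$ exceeds
$\KK\sigma(\tau)$ by at least
$$
\frac {1} {1-\rho}\left(C_1\int S_t\,(U(\tau)-\hat U)\,d\nu
-C_0U(\tau)\Sigma\right),
$$
which is non-negative by \eqref{cheb}. Lemma \ref{comparison} gives
$\nu' \leq C_1U\nu$. Substitute this in \eqref{second}.
\end{pf}

\section{The phase-parameter relation}

\subsection{Boxes}

A {\it box} is a good level $y$ together with an increasing landing branch
$\psi$ to $y$ whose landing domain $K$ contains $v$. Unless $f$ is Misiurewicz,
every good level carries a box. We write
$$
I=(-y,y), \qquad s=y^\ell, \qquad L=|K|, \qquad v=\psi(\xi y), \quad -1<\xi<1.
$$
Define $y' \leq y$ by $f(y')=\psi(-y)$, so that
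\begin{equation} \label{central}
(y')^\ell \asymp (1+\xi)L, \qquad (y')^\ell \leq L.
\end{equation}
The interval $I'=(-y',y')$ is the central domain of the first return map to
$I$. Up to sign the central branch is $g=\psi^{-1} \circ f$, which decreases
from $\xi y$ to $-y$ on $[0,y']$. We call the box {\it periodic} if $y'=y$ and
$\xi \geq 0$.

\begin{lemma} \label{newlevels}
\begin{enumerate}
\item Any level for which $y'=y$ and $\xi \geq 0$ is good.
\item If a box has $y'<y$, then $y'$ is a good level, and no gap in $[y',y]$
has $\omega=0$.
\item Let a box have $\xi>0$, and let $g(p)=p$. If $g^2(\omega)=-p$ for some
$0<\omega<p$, then $\omega$ is a good level.
\end{enumerate}
\end{lemma}

\begin{pf}
(1) Every point of $I$ returns to $I$, while a point $\omega(G)>0$ does not. If
$y$ is the inner endpoint of a gap $G$, then $\psi=\chi_G$, and $\xi \geq 0$
gives the required zero.

(2) The point $y'$ is a level which never returns to $I$. By \eqref{trap}, no
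gap in $[y',y]$ has $\omega<y'$. The other gaps are those of the good level
$y$.

(3) There is $p' \in (\omega,p)$ with $g^2(p')=-p'$. So $p$ is repelling by S2,
and $\omega$ is a level, which is not periodic. Suppose that a gap
$G \subset [\omega,y]$ has $\omega(G)<\omega$. The orbit of $\omega$ eventually
meets $[-y,y]$ only at $\pm p$, so by \eqref{trap} the inner endpoint of $G$ is
$p$. But then $\omega(G)=\omega$.
\end{pf}

A box at the level $y'$ is the {\it child} of the given box. A box is
{\it $\delta$-small} if $L \leq \delta s$; then $y' \leq \delta^{1/\ell}y$.

Let $\lambda=y'/y \leq 1/2$, and let $\tilde K$ be a landing domain to $y'$
which meets $f(I')$. Its branch is the composition of $\psi$ with inverses of
non-central return branches to $I$. So it extends to $I$, with image in $K$,
and all orbits of the extension avoid $I'$ before their last point. By S1,
\begin{equation} \label{inside}
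|\tilde K| \lesssim \lambda\dist(\tilde K,f(y')) \leq \lambda\,(y')^\ell.
\end{equation}
In particular the child is $C\lambda$-small.

We fix a small $\delta_1>0$, and call {\it narrow} the children of
$\delta_1$-small boxes. By \eqref{inside}, in a narrow box all landing domains
meeting $f(I)$ are much shorter than $s$, and the return domains have small
hyperbolic length in $I$. So the non-central return branches expand the
hyperbolic metric of $I$ by at least $2$.

\subsection{The speed of the critical value}

Let $y$ be a good level, and write $U=U(y)$. For $X$ in a landing domain to $y$
let $\Sigma(X)$ refer to its landing orbit. The chain rule gives
\begin{equation} \label{alpha}
\alpha'(X)=\ell U-\Sigma(X).
\end{equation}
The function $\theta(X)=1-\alpha(X)-\ell U(v-X)$ vanishes at $f(y)$, so
\begin{equation} \label{theta}
\theta(X)=\int_{f(y)}^X \Sigma, \qquad \theta(v) \gtrsim Us.
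\end{equation}
Since $\theta(v)=1-\alpha(v)>0$, the critical value crosses landing domains
from left to right as $a$ grows. In a box,
\begin{equation} \label{xi}
\frac {d\xi} {da}=\frac {\theta(v)} {y\psi'(\xi y)} \asymp
\frac {\theta(v)} {L}.
\end{equation}
By \eqref{alpha}, $L/s$ does not increase with $a$.

Put $\Sigma_K=\Sigma(\psi(0))$ and $Q=\theta(f(y'))/L$.

\begin{lemma} \label{harnack}
In every box, $\Sigma \asymp \Sigma_K$ on $K$. In a narrow box,
$\Sigma_K \lesssim Q$.
\end{lemma}

\begin{pf}
The quantities $\Sigma$ and $A$ are the derivatives of $\ln|Df^n(x_1)|$ in $a$
and in $\ln|x/y|$. Hence $x\,\partial_x\Sigma=\dot A$. By \eqref{Adot} and
Lemma \ref{sums}, $y|\partial_x\Sigma| \lesssim \sum|u_j| \lesssim \Sigma$,
which gives the first assertion.

Now let the box be narrow, and let $-(1+c_0)y \leq x<-y$. Then $\psi(x)$ lies
between $f(y)$ and $f(y')$, and for almost every $x$ its landing orbit is a
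continuation of $x_1,\dots,x_n$. Let $u_j$ refer to this longer orbit. If
instead we keep $x/y$ constant, the velocities are
$\tilde u_j=u_j+\rho_j(U-u_n)$. So
$\sum_{j \leq n}|\tilde u_j| \lesssim \Sigma(\psi(x))$. As above,
$\tilde\Sigma=N\sum_{j \leq n}\tilde u_j$ satisfies
$|\tilde\Sigma|+y|\partial_x\tilde\Sigma| \lesssim \Sigma(\psi(x))$. Thus
$\Sigma_K \asymp \tilde\Sigma(-y)$ is at most a constant times the average of
$\Sigma \circ \psi$ over this range of $x$. By \eqref{theta} that average is
$\lesssim Q$.
\end{pf}

\subsection{Segments} \label{segments}

A {\it segment} is an interval $J$ of parameters along which a box is
continued, and such that $\xi \to 1$ at the right end of $J$. It is narrow, or
$\delta$-small, if all its boxes are.

Suppose that a smaller good level, given by Lemma \ref{newlevels}, is defined
along $J$. Its landing domains inside $K$ are crossed from left to right. So
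$J$ is the disjoint union of segments for that level and of Misiurewicz
parameters.

\proclaim{Phase-Parameter relation.}
{If $a_1<a_2$ belong to a narrow segment, then
$$
\frac {d\xi} {da}(a_2) \leq C\,\frac {d\xi} {da}(a_1).
$$
The same holds in any segment where $\xi \geq -1+h$, with $C$ depending also on
$h>0$.}

\begin{pf}
By \eqref{theta}, \eqref{xi} and Lemma \ref{harnack},
$d\xi/da \asymp Q+(1+\xi)\Sigma_K$. On each landing domain between $f(y)$ and
$f(y')$, the logarithmic derivative of $\Sigma\,dX$ is at most $CU$, by
Proposition \ref{accel} and \eqref{alpha}. That of $\Sigma_K$ is at most $CU$,
and that of $1/L$ is at most $C\Sigma_K$. Since $U \lesssim \Sigma_K$, from
$a_1$ to $a_2$ both $Q$ and $\Sigma_K$ are multiplied by at most
$\exp(C\int\Sigma_K\,da)$. If $\xi \geq -1+h$, then
$\int\Sigma_K\,da \lesssim 1/h$, and $1+\xi$ grows by a factor at most $2/h$.
In a narrow segment, $d\xi/da \asymp Q \gtrsim \Sigma_K$, so
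$\int\Sigma_K\,da \lesssim 1$.
\end{pf}

\begin{cor} \label{measure}
Let $J$ be as in the Phase-Parameter relation, with constant $C$.
\begin{enumerate}
\item For $0<\eta \leq 1$, the part of $J$ where $\xi \geq 1-\eta$ has length
at least $\eta|J|/2C$.
\item If $E \subset J$, and $\xi(E)$ has density at most $\eta$ in every
interval $[\xi_*,1) \subset \xi(J)$, then $|E| \leq C\eta|J|$.
\end{enumerate}
\end{cor}

\begin{pf}
Up to a factor $C$, the function $da/d\xi$ is non-decreasing. A positive
non-decreasing function is a superposition of indicators of intervals
$[\xi_*,1)$.
\end{pf}

\section{Statistics of the principal nest} \label{stat}

Let $\GG$ be the set of parameters which are regular, or Misiurewicz, or for
which all cycles are repelling and
\begin{equation} \label{ST}
\sum_{j \geq 0}\frac {1} {|Df^j(v)|}<\infty, \qquad
\sum_{j \geq 0}\frac {1} {Df^j(v)}>0.
\end{equation}
In this section we show that $\GG$ fills a definite part of a segment.

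\subsection{Decay of geometry}

\begin{lemma} \label{decay}
Let $J$ be a narrow $\delta$-small segment, with $\delta \leq \delta_1$. The
parameters in $J$ whose box has a child which is not $\delta^2$-small have
measure $\lesssim \delta^{1/2\ell}|J|$.
\end{lemma}

\begin{pf}
The landing domain of the child is $\psi(P)$, where $P \subset I$ is the
landing domain to $y'$ containing $\xi y$. Let the {\it depth} of $P$ be the
number of returns to $I$ which take it onto $I'$. A domain of depth $i$ has
length $\lesssim 2^{-i}y$. If $1+\xi \geq \delta$ and the child is not
$\delta^2$-small, then $|P| \gtrsim \delta^3y$ by \eqref{central}. So the depth
is at most $i_0=C\ln(1/\delta)$.

Fix $a_* \in J$, with position $\xi_*$. Each $P$ of depth $i$ lies in an
interval mapped diffeomorphically onto $I$ by $i$ returns, and for fixed $i$
these intervals are disjoint. By S1, $|P|$ is at most $C\delta^{1/\ell}$ times
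the length of the part of this interval to the right of $P$. So at the
parameter $a_*$, the domains of depth at most $i_0$ which meet $[\xi_*y,y]$
satisfy
\begin{equation} \label{phase}
\sum |P|/y \lesssim i_0\,\delta^{1/\ell}(1-\xi_*).
\end{equation}
No other domain of depth at most $i_0$ is crossed after $a_*$.

We transfer this to the parameters after $a_*$ with
$1+\xi \leq 2(1+\xi_*)$. By \eqref{theta} and \eqref{xi},
$\int_J U(y)\,da \lesssim \delta$, so $y$ grows by a bounded factor. By
\eqref{central} so does $y'$, that is, $\int U(y')\,da \lesssim 1$ over these
parameters. For $P \neq I'$, the landing orbits of $f(P)$ are admissible, by
Lemma \ref{newlevels}(2) and \S\ref{goodlevels}. Points $x \in P$ satisfy
$|(\ln|x|)^{\textstyle\cdot}| \lesssim U(y')$, by \eqref{u}. So \eqref{alpha}
at the level $y'$ gives $(\ln|P|)^{\textstyle\cdot} \leq CU(y')$, which is also
true for $P=I'$. Hence each $|P|/y$ grows at most by a bounded factor.

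Let $\theta_1$ and $\xi_1$ refer to the child. Differentiating
$(y')^\ell=v-f(y')$ gives $\ell(y')^\ell(U(y')-U(y))=\theta(f(y'))$. So by
\eqref{theta} and Lemma \ref{harnack},
$\theta_1(v) \gtrsim \theta(f(y')) \asymp \theta(v)$. By \eqref{xi},
$$
\frac {d\xi_1} {da} \gtrsim \frac {y} {|P|}\,\frac {d\xi} {da}.
$$
Therefore, while $P$ is being crossed, $\xi$ increases by at most a constant
times the value of $|P|/y$ at $a_*$.

The part of $[\xi_*,1)$ where $1+\xi \geq \delta$ is covered by
$O(\ln(1/\delta))$ ranges of this kind. So by \eqref{phase} the bad values of
$\xi$ have density $\lesssim \delta+\delta^{1/\ell}\ln^2(1/\delta)$ in
$[\xi_*,1)$. Apply Corollary \ref{measure}(2).
\end{pf}

\subsection{Summability}

\begin{lemma} \label{summable}
Suppose that $f$ has a sequence of boxes, each the child of the previous one,
which are $\eta_n$-small with $\sum\eta_n^{1/\ell}<\infty$. Then $a \in \GG$.
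\end{lemma}

\begin{pf}
The levels tend to $0$, so all cycles are repelling. We may assume that all the
boxes are narrow and all $\eta_n$ are small. If $X \in f(I_n)$ first lands in
$I_n$ at time $m$, put $\Theta_n(X)=\sum_{j=0}^m 1/Df^j(X)$. Let $M_n$ be the
supremum over $X$ of the corresponding sum of absolute values. It is finite by
S3.

We drop the index $n$ from the notation for the box. Let $X \in f(I')$ land in
$I'$, and let $z_1,\dots,z_k$ be its visits to $I$, up to $z_k \in I'$. For
$i<k$ let $1/t_i$ be the modulus of the derivative of the iterate taking $X$ to
$f(z_i)$. We claim that
\begin{equation} \label{ti}
\sum_{1 \leq i<k}t_i \lesssim \eta_n^{1/\ell}.
\end{equation}
If $|z_i| \geq y/2$, then $t_i \leq t_{i-1}/2$ for $i>1$, and
$t_i \lesssim \eta_n$ for $i=1$, by the bounds on landing domains. Suppose that
$|z_i|<y/2$. By hyperbolic expansion, the derivative from $X$ to $z_i$ is at
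least
$$
c\,2^i\,\frac {y} {L}\,\frac {y} {y-|z_1|} \gtrsim \frac {2^iy} {(y')^\ell},
$$
where we used $(y')^\ell \geq X-f(y') \gtrsim L(y-|z_1|)/y$. Since
$|z_i| \geq y'$, we get $t_i \lesssim 2^{-i}y'/y$. This proves \eqref{ti}.

It follows that $M_{n+1} \leq (1+C\eta_n^{1/\ell})M_n$, so the first series in
\eqref{ST} converges. For the second, differentiating the landing orbit gives
$$
\Theta_n(X)=\theta(X)+\ell U(v-X)+Uf^m(X)/Df^m(X).
$$
By \eqref{theta}, $|\Theta_n(X)| \lesssim \theta(v)$ and
$\Theta_n(v)=(1+O(\eta_n))\theta(v)>0$. So \eqref{ti} gives
$\Theta_{n+1}(v)=(1+O(\eta_n^{1/\ell}))\Theta_n(v)$, and the limit is positive.
\end{pf}

\begin{cor} \label{small}
There is $\delta_0>0$ such that $|J \cap \GG| \geq |J|/2$ for every
$\delta_0$-small segment $J$.
\end{cor}

\begin{pf}
Up to Misiurewicz parameters, $J$ is a disjoint union of narrow $\delta$-small
segments, with $\delta=C\delta_0^{1/\ell}$. Since $L/s$ does not increase, the
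parameters in such a segment whose child is $\delta^2$-small again form a
disjoint union of narrow segments. So we can apply Lemma \ref{decay}
repeatedly. We discard a proportion at most $C\sum_n\delta^{2^n/2\ell} \leq 1/2$
of $J$. Each remaining parameter is Misiurewicz or is covered by Lemma
\ref{summable}.
\end{pf}

\subsection{Leaving bounded geometry}

\begin{lemma} \label{leave}
For every $h>0$ there is $c(h)>0$ such that $|J \cap \GG| \geq c(h)|J|$ for
every segment $J$ where $\xi \geq -1+h$.
\end{lemma}

\begin{pf}
Let $\eta>0$ be small, and consider the part of $J$ where $\xi \geq 1-\eta$.
There $L \asymp (y')^\ell$. The fixed point $p$ of $g$ satisfies
$p^\ell \asymp (\xi-p/y)L$. This gives first $p \gtrsim y'$, and then
$p \leq (1-c)y$. Define $x>0$ by $g(x)=-p$. Then
$(y')^\ell-x^\ell=\psi(-p)-\psi(-y) \gtrsim L$, so $x \leq (1-c)y$. If $\eta$
is small, there is therefore $\omega<p$ with $g(\omega)=x$, and
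$\omega^\ell=\psi(\xi y)-\psi(x) \gtrsim L$. By Lemma \ref{newlevels}(3),
$\omega$ is a good level.

Suppose that $\xi y$ lies in a landing domain $P$ to $\omega$. As
$\omega \leq (1-c)y$, Lemma \ref{sums} shows that a neighborhood of $P$ of
width $c|P|$ is mapped into $I$. It cannot contain the nice point $y$, so
$|P| \lesssim \eta y$. Hence $|\psi(P)| \lesssim \eta\,\omega^\ell$, and the box
at the level $\omega$ is $C\eta$-small.

Fix $\eta$ with $C\eta \leq \delta_0$. Our part of $J$ then consists of
Misiurewicz parameters and of $\delta_0$-small segments. Apply Corollaries
\ref{small} and \ref{measure}(1).
\end{pf}

\section{Main Theorems}

\subsection{Finding boxes}

\begin{lemma} \label{cases}
For every parameter, one of the following holds.
\begin{enumerate}
\item The map is regular or Misiurewicz.
\item Some box has a point $t \in (0,y')$ with $|g(t)|=t$ and $|g'(t)|=1$.
\item There are infinitely many periodic boxes.
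\item There is a box at the level $\omega$ of a periodic box, and its
successive children are all defined, with levels $y_n \to 0$.
\end{enumerate}
Each box in {\rm (3)} or {\rm (4)} continues along a segment whose left
endpoint is the given parameter.
\end{lemma}

\begin{pf}
Suppose that (1), (2) and (3) fail. The level $B$ carries a periodic box. Take
the periodic box of smallest level $y$. It has $\xi>0$, and the fixed point $p$
of $g$ is repelling. So $p$ is a level and $G=(p,y)$ is a gap.

Assume that $\omega(G)=0$. If $g^2$ vanishes in $[0,p]$, then $p$ carries a
periodic box, contrary to the choice of $y$. Otherwise $|g^2|^\ell$, as a
function of $t^\ell$, is an increasing self-map of $[0,p^\ell]$ for which
$p^\ell$ is repelling. It is convex by Lemma \ref{onegap}(2), so it has an
attracting fixed point, which is excluded. Hence $\omega(G)>0$.

Let $y_0=\omega(G)$ and $y_{n+1}=y_n'$. These levels are not periodic, so they
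decrease strictly. Assume that their limit $y_\infty$ is positive. If the
return times of $0$ are unbounded, then $0$ never returns to
$(-y_\infty,y_\infty)$, and all cycles are repelling by S2. This is case (1).
Otherwise the central branch $g$ is eventually the same,
$g(y_\infty)=-y_\infty$ and $|g(0)| \leq y_\infty$. All fixed points of $-g$ in
$(0,y_\infty]$ are repelling, which forces $g(0) \geq 0$. So $y_\infty$ carries
a periodic box, a contradiction. This proves (4).

When $a$ grows, in a periodic box both $y$ and $\xi$ increase. So does the
modulus of the multiplier of the boundary cycle, whose logarithmic derivative
is the limit of $\Sigma$ at $f(y)$. Hence the box persists until $\xi=1$. Along
this segment the level $\omega$ increases, so it persists too. The remaining
boxes are covered by \S\ref{segments}.
\end{pf}

\begin{lemma} \label{neutral}
Case {\rm (2)} occurs for at most countably many parameters.
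\end{lemma}

\begin{pf}
For each itinerary the equations $|f_a^n(t)|=t$ and $|Df_a^n(t)|=1$ are real
analytic. If there were uncountably many such parameters, at one of them the
point $t$ would have a differentiable continuation which remains neutral. Let
$u$ be its logarithmic velocity and $\rho=g(t)/tg'(t)=\pm1$. Comparing with the
motion in which $g(t)/y$ is constant, we find
$$
\ell t^\ell(1-\rho)(u-U)=\theta(f(t))>0.
$$
So $\rho=-1$ and $u>U$. The logarithmic derivative of the multiplier is then
$\Sigma+A\,(u-U)$, where $\Sigma$ and $A=S_y$ refer to the landing orbit of
$f(t)$. It is positive, which is a contradiction.
\end{pf}

\subsection{Full measure}

\begin{thm} \label{full}
The set $\GG$ has full Lebesgue measure.
\end{thm}

\begin{pf}
Let $a \notin \GG$ be in case (3) or (4). By Lemma \ref{neutral} it is enough
to show that $a$ is not a density point of the complement of $\GG$. Let $J_n$
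be the segments of Lemma \ref{cases}.

Every box of $f_a$ has $L \lesssim s$. Indeed, if $L/s$ were large, Lemma
\ref{sums} would extend the central branch to a contraction of $[-2y,2y]$, and
$f_a$ would be regular. The least return time $n_*$ of $I$ to itself is
constant along a segment. By \eqref{theta}, \eqref{xi} and Corollary
\ref{sigma}, $d\xi/da \gtrsim n_*s/L$. Since $n_* \to \infty$ along our
sequence of boxes, $|J_n| \to 0$.

If $\xi_n(a)$ does not tend to $-1$, Lemma \ref{leave} applies to infinitely
many $J_n$ with the same $h$. This includes case (3). If $\xi_n(a) \to -1$,
then $y_{n+1}/y_n \to 0$ by \eqref{central}. By \eqref{inside}, $J_n$ is
$\delta_0$-small for large $n$, and Corollary \ref{small} applies. In both
cases $\GG$ has positive upper density at $a$.
\end{pf}

\subsection{Proof of Theorems A and B}

We use the Main Theorem of \cite{GS}. It allows any real critical order
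$\ell>1$, and for our family it reads as follows.

\proclaim{Theorem (Gao-Shen).}
{Suppose that all cycles of $f_{a_0}$ are repelling, that
$\sum_j|Df_{a_0}^j(v)|^{-1}<\infty$ and that $\sum_j1/Df_{a_0}^j(v) \neq 0$,
where $a_0$ is an interior parameter. Then $a_0$ is a Lebesgue density point of
the set $\mathcal Z$ of parameters $a$ such that $f_a$ is Collet-Eckmann and
$\inf_{n \geq 1}n^\beta|f_a^n(0)|>0$ for every $\beta>1$.}

In \cite{GS} the maps act on $[0,1]$. Rescaling $[-B,B]$ affinely gives a
regular family in their sense. It multiplies the transversality sum by a
positive constant, since the additional terms telescope and
$|Df^j(v)| \to \infty$.

By the Lebesgue density theorem, almost every parameter with only repelling
cycles which satisfies \eqref{ST} lies in $\mathcal Z$. So does every
Misiurewicz parameter, by S3. By Theorem \ref{full}, almost every parameter is
regular or belongs to $\mathcal Z$. This proves Theorems A and B. \qed

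\end{document}
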